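\documentclass[reqno,english]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\title[Ancient compact solutions of the Yamabe flow]{A classification of ancient compact solutions\\ of the Yamabe flow by their profiles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
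We classify the ancient solutions of the Yamabe flow on any closed manifold, up to a conformal factor which is polynomial in $\log|t|$ and in a bound for the rescaled curvature. They correspond to Lipschitz functions which are monotone in time and obey one integral inequality. In particular, the solutions which are of type I up to a logarithmic factor are classified up to a logarithmic factor. No symmetry, energy bound or curvature sign is assumed.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

Throughout, $(M,g_0)$ is a closed connected manifold of dimension $n\ge3$, with distance $d$ and balls $B(x,\si)$, and
$$a=\frac{n-2}2,\qquad p=\frac{n+2}{n-2},\qquad \alpha=\frac1{p-1}=\frac a2,\qquad \beta=\alpha+1=\alpha p .$$
The metric $g=u^{\frac4{n-2}}g_0$ has scalar curvature $R=u^{-p}Lu$, where $L=-c_n\Delta+R_0$ and $c_n=4(n-1)/(n-2)$. Hamilton's {\em Yamabe flow}
\be\label{eq-YF}
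\frac{\partial g}{\partial t}=-R\,g
\ee
is therefore the {\em fast diffusion equation}
\be\label{eq-u}
(u^p)_t=-\beta\,Lu .
\ee
Its forward behavior is understood through the work of Chow \cite{Ch}, Ye \cite{Y}, Schwetlick and Struwe \cite{SS} and Brendle \cite{B1,B2}. We study its behavior as $t\to-\infty$.

\begin{defn}[Ancient solutions]
A solution of \eqref{eq-YF} is ancient if it is defined on $M\times(-\infty,t_0]$ for some $t_0$. It is of type I if $|t|\max_M|\Rm|$ stays bounded as $t\to-\infty$, and of type II otherwise.
\end{defn}

By the maximum principle an ancient solution has $R\ge0$. So either it is static and scalar flat, or its conformal class has positive Yamabe constant. We assume from now on that $R_0>0$.

\smallskip
In dimension two the flow is the Ricci flow, and Daskalopoulos, Hamilton and Sesum \cite{DHS} proved that its only ancient solutions on $S^2$ are the round and the King--Rosenau solutions. Both have analogues on $S^n$ (see King \cite{K}), but for $n\ge 3$ there are many more.

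\smallskip
{\em Merging traveling waves.} Daskalopoulos, del Pino, King and Sesum \cite{DDKS1,DDKS2} constructed four and five parameter families of rotationally symmetric type I solutions. For $t\ll0$ these consist of a long cylinder capped by two shrinking solitons with independent speeds.

\smallskip
{\em Finitely many bubbles.} Daskalopoulos, del Pino and Sesum \cite{DDS} found type II towers of spheres. Chen, Kim and Musso \cite{CKM1} found solutions without rotational symmetry. In \cite{CKM2} they proved that an ancient solution in the round class with volume $O(|t|^{n/2})$ splits into finitely many spheres. They also determined the motion of these spheres when the solution is radial or the centers are separated. The only type I solutions with this volume growth are the round ones, so the traveling waves lie outside that theory.

\medskip
These results leave open what a general ancient solution looks like. Where can it concentrate as $t\to-\infty$, how fast, and how does the answer depend on the conformal class? To make the question precise we write
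\be\label{eq-rho}
s=\log|t|,\qquad g(t)=|t|\,\rho(\cdot,s)^{-2}g_0,\qquad\mbox{that is,}\quad u=|t|^\alpha\rho^{-a}.
\ee
Thus $\rho(x,s)$ is the $g_0$-length of a unit vector of the rescaled metric $g(t)/|t|$. For the traveling waves one should think of $\rho\approx\min_\pm\,(d(x,x_\pm)+|t|^{-b_\pm})$, where $x_\pm$ are the poles and $b_\pm$ are proportional to the two speeds. We will find all functions $\rho$ that occur, with a precision which is set by the curvature.

\begin{defn}[Gauges and equivalence]\label{defn-gauge}
A gauge is a nondecreasing function $\om(s)\ge s$, defined for large $s$, such that $1/\om$ is $1$-Lipschitz. An ancient solution is of order $\om$ if $|t|\,|\Rm|\le\om^C$ for some $C$ and all $t\ll0$. Two families of metrics, or of positive functions, are $\om$-equivalent if $\om^{-C}g\le g'\le\om^Cg$ on $M$ for some $C$ and all $t\ll0$.
\end{defn}

The main example is $\om=\log|t|$, which covers all type I solutions. {\em Every ancient solution is of order $\om$ for some gauge.} Indeed, if $k(s)$ is a continuous nondecreasing majorant of $s+|t|\max|\Rm|$, one may take $1/\om(s)=\inf_{h\ge0}(h+1/k(s+h))$.

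\begin{defn}[Profiles]\label{defn-profile}
An $\om$-profile is a locally Lipschitz function $r(x,s)$ with values in $(0,1]$, defined for $x\in M$ and large $s$, such that for some $N$
\begin{itemize}
\item[(P1)] $|r(x,s)-r(y,s)|\le d(x,y)$;
\item[(P2)] $0\le-\partial_s\log r\le\om^N$;
\item[(P3)] $\int_{B(x,\si)}r(\cdot,s)^{-\frac{n+2}2}\le\om^N\si^{\frac{n-2}2}$ for all $x\in M$ and $0<\si\le1$.
\end{itemize}
\end{defn}

The main result says that these conditions are the only constraints.

\begin{thm}\label{thm}
Let $(M,g_0)$ be a closed connected manifold of dimension $n\ge3$ with $R_0>0$, and let $\om$ be a gauge.
\begin{itemize}
\item[(i)] Every ancient solution of order $\om$ in the class of $g_0$ is $\om$-equivalent to $|t|\,r^{-2}g_0$ for some $\om$-profile $r$.
\item[(ii)] For every $\om$-profile $r$ there is an ancient solution of order $\om$ which is $\om$-equivalent to $|t|\,r^{-2}g_0$.
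\end{itemize}
Hence, modulo $\om$-equivalence, ancient solutions of order $\om$ are in one-to-one correspondence with $\om$-profiles.
\end{thm}

The answer involves neither the Weyl tensor nor the mass, and it is the same for all positive conformal classes on $M$. Two consequences show how far the picture of \cite{DDKS1} extends. First, at the cost of a logarithm, the two poles may be replaced by a set of dimension up to $(n-2)/2$, and the two speeds by an arbitrary bounded function.

\begin{cor}\label{cor1}
Let $\Lambda\subset M$ be compact and nonempty. Assume that each $\Lambda\cap B(x,\si)$ can be covered by $C(\si/\si')^{\frac{n-2}2}$ balls of radius $\si'$, whenever $0<\si'\le\si$. Let $b:\Lambda\to[0,\infty)$ be bounded. Then there is an ancient solution with $|\Rm|\le(\log|t|)^C/|t|$ which agrees with
$$|t|\,\Big(\inf_{y\in\Lambda}\big(d(\cdot,y)+|t|^{-b(y)}\big)\Big)^{-2}g_0$$
up to a factor $(\log|t|)^{\pm C}$, for $t\ll0$.
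\end{cor}

The second is a parabolic counterpart of the dimension bound of Schoen and Yau \cite{SY} for complete conformal metrics on domains of the sphere.

\begin{cor}\label{cor2}
If an ancient solution has $|\Rm|\le|t|^{-1+o(1)}$, then the set
$$\Big\{x\in M:\ \limsup_{t\to-\infty}\frac{\log(g(t)/g_0)(x)}{\log|t|}>1\Big\}$$
has Hausdorff dimension at most $\frac{n-2}2$. Every dimension in $[0,\frac{n-2}2]$ occurs in every positive conformal class.
\end{cor}

Let us describe the {\em ansatz} for (ii). To each dyadic ball which the profile reaches we attach a tiny shrinking sphere, which becomes extinct when the profile leaves that ball. Seen backward in time, the spheres are born one after another and then repel each other forever. There may be infinitely many, nested in one another, and we do not try to solve their joint dynamics. Instead, every time $\log|t|$ doubles, each sphere receives a newborn partner. The force within a pair dominates all other forces, including those due to the geometry of $M$. The motion thus reduces to a sequence of two body problems. We call the descendants of one sphere a {\em cascade}.

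\smallskip
Section \ref{sec-construction} contains this construction (Theorem \ref{thm1}). In section \ref{sec-geom} we bound the curvature of the resulting solutions (Theorem \ref{thm2}) and show that every ancient solution has a profile (Theorem \ref{thm3}). Theorem \ref{thm} and its corollaries are deduced at the end.

\begin{remark}[Precision of the result]
Theorem \ref{thm} is not a uniqueness theorem. For example, it does not see bubbles whose scales are powers of $\log|t|$, such as those of \cite{DDS,CKM1,CKM2}. It also does not decide which classes contain a solution that is exactly of type I. Some do not, as Remark \ref{rem-log} shows.
\end{remark}

\begin{remark}[Related work and methods]
The model for \cite{DDKS1} was the work of Hamel and Nadirashvili on the KPP equation, whose classification conjecture \cite{HN} was recently proved in \cite{GWZ}. There the solutions are superpositions of fronts, while here they are superpositions of spheres. Our law of motion for a pair is that of \cite{DDS,CKM2}. Topological shooting and orthogonality conditions on $u^p$ are used for finitely many bubbles in \cite{CKM2}. Since our energy is unbounded, we use weighted $L^1$ estimates in the spirit of Herrero and Pierre \cite{HP}, together with the truncation method of Boccardo and Gallou\"et \cite{BG}. Part (i) uses Ye's reflection argument \cite{Y} on the sphere. It also needs a substitute for reflection on general manifolds, which we obtain from the two point method of \cite{AC,KNV}.
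\end{remark}

\section{The construction of cascades of bubbles}\label{sec-construction}

We fix a gauge $\om$ and an $\om$-profile $r$. This section is devoted to the following result.

\begin{thm}\label{thm1}
There are $C$, $t_0$ and a positive solution $u$ of \eqref{eq-u} on $M\times(-\infty,t_0]$ with
\be\label{eq-twosided}
\om^{-C}\,|t|^\alpha r^{-a}\le u\le\om^C\,|t|^\alpha r^{-a}.
\ee
\end{thm}

After multiplying $g_0$ by a large constant, we may assume that its injectivity radius exceeds $100$. We will choose large exponents $N_1,N_2,K,N_3$, a small $\eta>0$, a large $\Gamma$ and a large $s_0$, in this order. We set $t_0=-e^{s_0+1}$. Constants $c,C$ may depend on $M,g_0,r$ and the exponents. Dependence on $\eta$ is displayed until $\eta$ is fixed, and dependence on $\Gamma$ is always displayed. By $o(1)$ we mean a quantity which tends to $0$ as $s_0\to\infty$, uniformly in all variables and indices, when the other constants are fixed. Note that $\om$ changes at most by a factor $2$ when $s$ changes by $1/(2\om)$.

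The Green function of $L$ satisfies $G(x,y)\asymp d(x,y)^{2-n}$ and $G(x,y)=c\,d(x,y)^{2-n}(1+O(d(x,y)))$. For $x'\in M$ and $0<\la\le1$ put
$$\theta=\frac{\la}{\la+d(\cdot,x')},\qquad\Phi=\la^{-a}\theta^{2a}.$$
Integrating $G$ over dyadic annuli gives
\be\label{eq-green}
L^{-1}(\Phi^p)\asymp L^{-1}(\Phi^p/\theta)\asymp\Phi,\qquad L^{-1}(\Phi^p/\theta^2)\le C\log(2/\la)\,\Phi .
\ee

For each $\si\in\{1,\frac12,\frac14,\dots\}$ choose a maximal $\si$-separated subset of $M$. A {\em cell} is a pair $Q=(x_Q,\si_Q)$, with $x_Q$ in the set chosen for $\si_Q$, for which
$$s_Q:=\min\{s\ge s_0:\ r(x_Q,s)\le4\si_Q\}$$
exists. We put
$$\om_Q=\om(s_Q),\qquad q_Q(s)=s\,\om_Q,\qquad\theta_Q=\frac{\si_Q}{\si_Q+d(\cdot,x_Q)}.$$
We order the cells by increasing $s_Q$. Ties are broken by decreasing $\si_Q$, and then arbitrarily. This order is denoted by $\prec$.

\begin{lem}[Counting cells]\label{lem-cells}
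There is $N_1\ge N+2$, independent of $s_0$, such that
\be\label{eq-count}
\log(2/\si_Q)\le\om_Q^{N_1},\qquad\sum_Q\om_Q^{-N_1}\theta_Q^a\le1\quad\mbox{on }M.
\ee
Moreover,
\be\label{eq-order}
Q'\prec Q\quad\Longrightarrow\quad\si_{Q'}>\si_Q/16\quad\mbox{or}\quad d(x_Q,x_{Q'})>3\si_Q .
\ee
\end{lem}

\begin{proof}
By (P2), $\log(1/r)\le C+s\om^N$. This gives the first bound. If $s_Q\le s$, then $r(\cdot,s)\le5\si_Q$ on $B(x_Q,\si_Q/2)$, and these balls are disjoint for cells of equal size. By (P3), a ball of radius $\si'\ge\si$ thus contains the centers of at most $C\om(s)^N(\si'/\si)^a$ such cells of size $\si$. Summing over dyadic $\si$ and $\si'$ gives $\sum_{s_Q\le s}\theta_Q^a\le\om(s)^C$. The second bound follows by grouping the cells according to the dyadic size of $\om_Q$.

If the conclusion of \eqref{eq-order} fails, then $r(x_Q,s_{Q'})\le4\si_{Q'}+3\si_Q\le4\si_Q$. Hence $s_Q\le s_{Q'}$ and $Q\prec Q'$.
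\end{proof}

We now define the cascades. The {\em stage} $k$ is the interval $2^k\le s<2^{k+1}$. Let $k_Q$ be the least integer with $2^{k_Q}\ge2s_Q$. The {\em bubbles} of $Q$ are the pairs $j=(Q,I)$, where $I$ is a finite subset of $\{k_Q,k_Q+1,\dots\}$; we write $j\in Q$. The bubble with $I=\emptyset$ is the {\em root}, and for it we set $s_j=s_Q$. For the others we set $s_j=2^{\max I}$, and we call $(Q,I\setminus\{\max I\})$ the {\em parent} of $j$.

{\em Positions.} Fix unit vector fields $e_Q$ on $B(x_Q,1)$ with uniformly bounded derivatives. Given a {\em seed} $y_Q\in\overline B(x_Q,\si_Q/2)$, put
$$\delta_{Q,k}=\si_Q\,(2^k\om_Q)^{-K},\qquad x_j=\exp_{y_Q}\Big(\sum_{k\in I}\delta_{Q,k}\,e_Q(y_Q)\Big)\in B(x_Q,\si_Q),$$
and $d_{ij}=d(x_i,x_j)$. If the index sets of $i,j\in Q$ first differ at $k$, then $\frac12\delta_{Q,k}\le d_{ij}\le2\delta_{Q,k}$. If they differ only at $k$, then $d_{ij}=\delta_{Q,k}$.

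{\em Scales.} Let $V_{z,\mu}(y)=c_*\big(\mu/(\mu^2+|y-z|^2)\big)^a$, with $c_*$ chosen so that $-c_n\Delta V_{z,\mu}=V_{z,\mu}^p$ on $\R^n$. Put
$$\gamma=\frac{\beta a\,c_*\int V^p}{p\int V^{p-1}(\partial_\mu V)^2}\quad\mbox{at }(z,\mu)=(0,1).$$
All bubbles of $Q$ have the scale
$$\la_j=\la_Q(s)=\si_Q\,\om_Q^{-K}\Big(2a\gamma\int_1^{\max(s,2^{k_Q})}2^{2aK\lfloor\log_2s'\rfloor}\,ds'\Big)^{-\frac1{2a}}.$$
Thus $\la_Q\asymp\si_Q\,q_Q^{-K}s^{-1/2a}$ for $s\ge s_Q-1$. The scale is constant for $s\le2^{k_Q}$, while
\be\label{eq-la}
-\frac d{ds}\log\la_Q=\gamma\Big(\frac{\la_Q}{\delta_{Q,k}}\Big)^{2a}\asymp\frac1s\qquad\mbox{in stage }k\ge k_Q .
\ee
Let $\theta_j,\Phi_j$ be the functions $\theta,\Phi$ for $(x_j,\la_j)$, and put
$$\psi_j=\Phi_j^p\big(\theta_j^{-1}+q_Q^{-N_1}\theta_j^{-2}\big),\qquad\Psi_j=L^{-1}\psi_j,\qquad\iota_{ij}=\frac{(\la_i\la_j)^a}{(\la_i+\la_j+d_{ij})^{2a}} .$$
By \eqref{eq-green} and \eqref{eq-count}, $\Psi_j\asymp\Phi_j$. Also $|\partial_t\Psi_j|\le C\Phi_j/|t|$, and
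\be\label{eq-pair}
\int\psi_j\Phi_i\le C\min\Big(\la_i^{-a}\int\psi_j,\ \la_i^a\Psi_j(x_i)\Big)\le C\iota_{ij}.
\ee

{\em Amplitudes.} Put $T_j=-e^{s_j}$. For a root let $h_j=|T_j|\,\om_Q^{-N_1}$ and $\varsigma_j=\om_Q^{-N_3}$. For the other bubbles let $h_j=|T_j|$ and $\varsigma_j=s_j^{-\beta}$. We say that $j$ is {\em alive} when $t\le t_j:=T_j-\eta h_j$, and then we set
$$H_j=T_j-t,\qquad A_j=(T_j-t)^\alpha .$$
For $t>t_j$ we set $H_j=h_j$ for a root, $H_j=|t|$ otherwise, and
$$A_j=(\eta h_j)^\alpha\Big[(1+\varsigma_j)\exp\Big(-\beta\int_{t_j}^t\frac{dt'}{H_j}\Big)-\varsigma_j\Big]_+ .$$
We say that $j$ is {\em fading} if $t>t_j$ and the expression in brackets is nonnegative. It is {\em present} if it is alive or fading.

Fix an initial time $t_*=-\exp(3\cdot2^{k_*})<t_0$, with $k_*$ an integer. We keep only the finite set $J$ of bubbles with $t_j>t_*$. From now on $t\in[t_*,t_0]$, and sums run over the present bubbles in $J$. The {\em approximating solution} $v$ and two auxiliary sums are
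$$v=\sum_jA_j\Phi_j,\qquad Z=\sum_j\frac{A_j\Phi_j}{H_j},\qquad F=\sum_jA_j\psi_j .$$
We write $v_Q,Z_Q$ for the contributions of the cell $Q$.

\begin{lem}[The approximating solution]\label{lem-ansatz}
For large $N_3$ the following hold.
\begin{itemize}
\item[(a)] At most $2^k$ bubbles of $Q$ are ever present in stage $k$. They satisfy $c\eta\,\om_Q^{-N_1}|t|\le H_j\le|t|$. We have $A_j^{p-1}=H_j$ if $j$ is alive, and $A_j^{p-1}\le\eta H_j$ if $j$ is fading.
\item[(b)] If several bubbles of $Q$ are present, they all have $H_j\ge\eta|t|/2$. In that case the parent $j'$ of a fading $j\in Q$ is alive, $A_{j'}\ge c|t|^\alpha$, and $\Phi_j\le Cs\,\Phi_{j'}$.
\item[(c)] $\sum_j\Phi_j\le\om^Cr^{-a}$ and $\max_{j\ \mathrm{alive}}A_j\Phi_j\ge\om^{-C}|t|^\alpha r^{-a}$.
\item[(d)] $\sum_j|A_j'|\Phi_j\le CZ$, where $A_j'$ is the left derivative.
\end{itemize}
\end{lem}

\begin{proof}
A fading root has $|s-s_Q|\le C\om_Q^{-N_1}\log\om_Q\le\om_Q^{-N-1}$. Any other fading bubble has $|t|\ge|T_j|/(2s_j)$. Together with the definitions and \eqref{eq-la}, this gives (a) and (b).

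It also shows that $\om_Q\le2\om(s)$ and $r(x_Q,s)\le5\si_Q$ whenever some $j\in Q$ is present. By (P1),
$$\Phi_j\le C(\si_Q/\la_Q)^a\,\theta_Q^a\,(\si_Q+d(\cdot,x_Q))^{-a}\le\om^C\theta_Q^a\,r^{-a}.$$
Now \eqref{eq-count} gives the upper bound in (c).

For the lower bound fix $(x,s)$ and let $s'=s-\om(s)^{-N-1}$, so that $r(x,s')\le2r(x,s)$. There is a cell with $r(x,s')/2<\si_Q\le r(x,s')$, $d(x,x_Q)\le\si_Q$ and $s_Q\le s'$. Its root $j$ is alive, since either $s-s_Q\ge1/(2\om_Q)$ or $\om(s)\le2\om_Q$. It satisfies $A_j\ge\om^{-C}|t|^\alpha$ and $\Phi_j(x)\ge\om^{-C}\si_Q^{-a}$. This proves (c), with exponents that do not depend on $N_3$.

Finally, $|A_j'|=\alpha A_j/H_j$ if $j$ is alive, and $|A_j'|\le\beta(A_j+\varsigma_jh_j^\alpha)/H_j$ if $j$ is fading. By (c), the terms $\varsigma_jh_j^\alpha\Phi_j/H_j$ of the fading roots add up to at most $\om^{C-N_3}|t|^{\alpha-1}r^{-a}\le v/|t|$, if $N_3$ is large. For any other fading bubble, this term is at most $C|t|^{\alpha-1}\Phi_j/s\le CA_{j'}\Phi_{j'}/|t|$, and each $j'$ is the parent of at most one fading bubble. Since $v/|t|\le Z$, we obtain (d).
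\end{proof}

Different cascades may be nested. We cannot keep them apart in $M$, but we can make their interaction small.

\begin{lem}[Choice of the seeds]\label{lem-seeds}
If $K$ is large, the seeds can be chosen so that every present bubble $i\in Q$ satisfies
\be\label{eq-sep}
\sum_{j\notin Q}\iota_{ij}\le q_Q^{-aK/2}.
\ee
\end{lem}

\begin{proof}
For $Q\ne Q'$ put
$$\mathcal I(Q,Q')=\sum_k2^{aKk/2}\sum_{i\in Q,\,j\in Q'}\sup\iota_{ij}.$$
Here the supremum is over the times in stage $k$ at which $i$ and $j$ are both present, and it is zero if there are none. Choose the finitely many seeds so as to minimize the sum of $\mathcal I$ over all pairs. Since $\mathcal I$ is symmetric, $\sum_{Q'}\mathcal I(Q,Q')$ is then at most its average over $y_Q$, the other seeds being fixed.

The map $y_Q\mapsto x_i$ is uniformly bi-Lipschitz, and $2a<n$. Hence the average of $\iota_{ij}$ is at most
$$\frac{C(\la_i\la_j)^a}{(\si_Q+\la_j+d(x_Q,x_j))^{2a}}\le Cq_Q^{-aK}\Big(\frac{\la_j}{\si_Q+\la_j+d(x_Q,x_j)}\Big)^a .$$
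The last fraction is at most $2\theta_{Q'}(x_Q)$. If $Q\prec Q'$, then by \eqref{eq-order} it is even at most $C\om_{Q'}^{-K}\theta_{Q'}(x_Q)$. In either order its $a$-th power is at most $C(\om_Q/\om_{Q'})^{N_1}\theta_{Q'}(x_Q)^a$. Scales change by a bounded factor within a stage, so \eqref{eq-count} and Lemma \ref{lem-ansatz}(a) give
$$\sum_{Q'}\mathcal I(Q,Q')\le C\sum_k2^{aKk/2}\,4^k\,(2^k\om_Q)^{-aK}\om_Q^{N_1}\le(2\om_Q)^{-aK/2}.$$
This implies \eqref{eq-sep}.
\end{proof}

The next inequality is what allows the number of bubbles to be unbounded.

\begin{lem}[Decoupling]\label{lem-key}
If $N_2$ and then $K$ are large, then
\be\label{eq-key}
v^{p-1}Z\le C\sum_j\frac{A_j^p\Phi_j^p}{H_j}+o(1)\,F .
\ee
The same holds if one cell is omitted from all the sums.
\end{lem}

\begin{proof}
Fix $(x,t)$ with $s$ in stage $k$. The argument is unchanged if a cell is omitted.

{\em Step 1: one cascade.} We show that $v_Q^{p-1}Z_Q$ is bounded by the right side of \eqref{eq-key}. This is clear if only one bubble of $Q$ is present. Otherwise let $i$ be one nearest to $x$, so that $d(x,x_j)\ge d_{ij}/2$ for $j\in Q$. At most $2^m$ present bubbles have index sets which first differ from that of $i$ at $k+1-m$. So by \eqref{eq-la}
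\be\label{eq-theta}
\sum_{j\in Q\setminus i}\theta_j^\alpha\le C\Big(\frac{\la_Q}{\delta_{Q,k+1}}\Big)^\alpha\sum_{m\ge0}2^{m-K\alpha m}=o(1).
\ee
Put $v'=v_Q-A_i\Phi_i$. H\"older's inequality gives
\be\label{eq-holder}
(v')^p\le\Big(\sum_{j\in Q\setminus i}A_j^p\Phi_j^p/\theta_j\Big)\Big(\sum_{j\in Q\setminus i}\theta_j^\alpha\Big)^{p-1}=o(1)\,|t|F .
\ee
We now use Lemma \ref{lem-ansatz}(b). If $v'\le\eta A_i\Phi_i$, then $v_Q\le2A_i\Phi_i$ and $Z_Q\le3A_i\Phi_i/H_i$. If not, then $v_Q^{p-1}Z_Q\le C_\eta(v')^p/|t|=o(1)F$.

{\em Step 2: far cells.} Call $Q$ {\em close} if $\theta_j(x)\ge q_Q^{-N_2}$ for some present $j\in Q$, and {\em far} otherwise. A close cell has $d(x,x_Q)\le2\si_Q$, so $\sum_{Q\ \mathrm{close}}q_Q^{-N_1}\le C$ by \eqref{eq-count}. The bubbles of a far cell have $\theta_j\le3q_Q^{-N_2}\theta_Q$, as one sees by distinguishing whether $d(x,x_Q)\le2\si_Q$ or not. Put $w=\sum_{Q\ \mathrm{far}}q_Q^{2N_1}v_Q$. Since $2\alpha=a$, H\"older's inequality and \eqref{eq-count} give
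\be\label{eq-w}
w^p\le|t|F\,\Big(\sum_{Q\ \mathrm{far}}\sum_{j\in Q}q_Q^{(2p+1)\alpha N_1}\theta_j^a\Big)^{p-1}=o(1)\,|t|F,
\ee
provided $N_2$ is large in terms of $n$ and $N_1$.

{\em Step 3: a close cell and its predecessors.} Let $Q$ be close, let $q=q_Q$, and let $i\in Q$ be a present bubble nearest to $x$. Put $v_{\prec Q}=\sum_{Q'\prec Q}v_{Q'}$. For $j\in Q'\prec Q$ we have $\la_j+d(x,x_j)\ge c\la_i$. Indeed, the first alternative in \eqref{eq-order} gives $\la_j\ge\la_i/16$, and the second gives $d(x,x_j)\ge\si_Q/2$. As $\la_i+d(x,x_i)\le q^{N_2}\la_i$, it follows that
$$\Phi_j\le Cq^{2aN_2}\iota_{ij}\la_i^{-a}\le Cq^{4aN_2}\iota_{ij}\Phi_i .$$
By \eqref{eq-sep}, $v_{\prec Q}\le Cq^{4aN_2-aK/2}|t|^\alpha\Phi_i$.

Moreover $\Phi_i^{p-1}v_Q\le C_\eta q^{p+1}F$. This is clear if only $i$ is present. Otherwise $v_Q\le s|t|^\alpha\Phi_i$, and the term of $F$ belonging to $i$ or to its parent is at least $c_\eta|t|^\alpha(\Phi_i/s)^p$. So for $K$ large
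\be\label{eq-old}
v_{\prec Q}^{p-1}\,v_Q\le q_Q^{-(2p+2)N_1}|t|F .
\ee

{\em Step 4: conclusion.} If no cell is close, then \eqref{eq-key} follows from \eqref{eq-w} and Lemma \ref{lem-ansatz}(a). Otherwise let $Q$ maximize $q_Q^{2N_1}v_Q$ among the close cells. Let $w'$ be the maximum of this quantity over the other close cells, or $0$ if there are none. Applying \eqref{eq-old} to the later of the two maximizing cells, we get
$$(w')^p\le q_Q^{-2N_1}|t|F .$$
We have $v-v_Q\le C(w+w')$ and $Z-Z_Q\le C_\eta(w+w')/|t|$. By Young's inequality,
$$v^{p-1}(Z-Z_Q)\le\frac{v_Q^p+C_\eta(w+w')^p}{|t|}\le v_Q^{p-1}Z_Q+o(1)F .$$
On the other hand $v\le v_Q+v_{\prec Q}+Cw''$ with $w''=q_Q^{-2N_1}w+w'$, and $Z_Q\le C_\eta q_Q^{N_1}v_Q/|t|$. Distinguishing whether $w''\le v_Q$ or not, we find
$$v^{p-1}Z_Q\le Cv_Q^{p-1}Z_Q+\frac{C_\eta q_Q^{N_1}}{|t|}\big(v_{\prec Q}^{p-1}v_Q+(w'')^p\big)\le Cv_Q^{p-1}Z_Q+o(1)F .$$
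Step 1 finishes the proof.
\end{proof}

The errors near an alive bubble $i\in Q$ will be measured by
$$\ep_i(t)=\Big(s+\log^2\frac{|t|}{T_i-t}\Big)^{-1}.$$
We have $q_Q^{-2}\le\ep_i\le1/s$ and $\la_i=o(\ep_i)$. If several bubbles of $Q$ are present, then $\ep_i\asymp1/s$. When $T_i-t$ changes by a bounded factor, $\ep_i$ and $\la_i$ change by a factor $1+o(1)$. The integral of $\ep_i\,dt/(T_i-t)$ over the part of any stage in which $i$ is alive is at most $C$.

Lemma \ref{lem-key} with $Q$ omitted gives $(v-v_Q)^p\le C|t|^\beta\sum_{j\notin Q}\psi_j$. We combine this with \eqref{eq-pair} and \eqref{eq-sep}, and we use H\"older's inequality as in \eqref{eq-holder} within $Q$. For large $K$ this yields
\be\label{eq-mass1}
\int(v-v_Q)^p\Phi_i=o(\ep_i)A_i^p,\qquad(v_Q-A_i\Phi_i)^p\le C|t|^\beta\sum_{j\in Q\setminus i}\Phi_j^p/\theta_j .
\ee
Since $\sum_{j\in Q\setminus i}\iota_{ij}\le C/s$, the function $v_i:=v-A_i\Phi_i$ therefore satisfies
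\be\label{eq-mass2}
\int v_i^p\Phi_i+A_i^{p-1}\int v_i\Phi_i^p\le C_\eta\,\ep_iA_i^p .
\ee

We next attach parameters to a true solution. Use normal coordinates $y$ at $x_i$. Let $\chi(y)$ be a cutoff function which is $1$ for $|y|\le1$ and $0$ for $|y|\ge2$. For
$$|\hat T-T_i|\le\tfrac12(T_i-t),\qquad|z|\le2\la_i,\qquad|a\log(\mu/\la_i)|\le3$$
define
$$P=L^{-1}(\chi V_{z,\mu}^p),\qquad U_i[\hat T,z,\mu]=(\hat T-t)^\alpha P .$$
Let $D$ stand for any of $\mu\partial_\mu,\mu\partial_{z_1},\dots,\mu\partial_{z_n}$, and abbreviate $V=V_{z,\mu}$. By \eqref{eq-green}, $P\asymp\Phi_i$ and $|DP|+|D^2P|\le C\Phi_i$. In these coordinates $G(y,y')$ is the Euclidean Green function times $1+O(|y|+|y'|)$. Hence $P-\chi V$ and $DP-\chi DV$ are $O\big((\la_i+d(\cdot,x_i))\Phi_i\big)$, and
\be\label{eq-P}
|LP-P^p|+|L(DP)-pP^{p-1}DP|\le C(\la_i+d(\cdot,x_i))\,\Phi_i^p .
\ee
We fix the parameters $(\hat T_i,z_i,\mu_i)(t)$ of $u$, and with them the function $U_i$, by requiring
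\be\label{eq-orth}
\int(u^p-U_i^p)\,X=0\quad\mbox{for }X=P\mbox{ and all }X=DP .
\ee
We also set
$$E_i(t)=A_i^{-p}\int|u^p-U_i^p|\,\Phi_i .$$
Consider \eqref{eq-orth} in the variables $\hat T/(T_i-t)$, $z/\la_i$, $\log\mu$. At $u=U_i$ its Jacobian is $A_i^p$ times a uniformly invertible diagonal matrix, up to $o(1)$. The implicit function theorem thus gives the following. If $A_i^{-p}\int|u^p-U^p|\Phi_i\le\delta$ for a small $\delta$ and some $U=U_i[\hat T,z,\mu]$ with parameters well inside the above range, then \eqref{eq-orth} has a locally unique solution within $C\delta$ of these parameters. It depends smoothly on $u$, and $E_i\le C\delta$.

For $\zeta=(\zeta_j^1,\zeta_j^2)_{j\in J}\in[-2,2]^{2|J|}$, let $u$ solve \eqref{eq-u} with
\be\label{eq-ivp}
u(\cdot,t_*)=\sum_{j\in J}U_j\big[\,T_j+s_0^{-1/2}\zeta_j^1(T_j-t_*),\ 0,\ \la_je^{\zeta_j^2/a}\,\big].
\ee
The condition $Lu\ge0$ holds at $t_*$ and is preserved by the flow, so $u$ is nonincreasing in $t$. We follow the parameters continuously from $t_*$ and put
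$$\xi_i^1=s_0^{1/2}\,\frac{\hat T_i-T_i}{T_i-t},\qquad\xi_i^2=a\log\frac{\mu_i}{\la_i}.$$
By \eqref{eq-mass2},
\be\label{eq-initial}
E_i\le C_\eta\ep_i,\qquad|z_i|=o(\la_i),\qquad\xi_i^m=\zeta_i^m+o(1)\qquad\mbox{at }t=t_* .
\ee
Define thresholds by $b_i^m(t)=1$, with the single exception $b_i^2(t_i)=\frac1{10}$.

\begin{defn}
The solution is controlled before $\bar t\in[t_*,t_0]$ if, for all $t\in[t_*,\bar t)$, all alive $i$ and $m=1,2$,
$$E_i\le\Gamma\ep_i,\qquad|z_i|\le\la_i,\qquad|\xi_i^m|\le b_i^m .$$
\end{defn}

In the next four lemmas $u$ is controlled before some $\bar t>t_*$, and all times are in $[t_*,\bar t)$. By Lemma \ref{lem-barrier} the solution continues smoothly past $\bar t$, so the conclusions also hold at $\bar t$.

\begin{lem}[Uniform barriers]\label{lem-barrier}
If $\eta$ is small, then
$$c\max_{j\ \mathrm{alive}}A_j\Phi_j\le u\le Cv .$$
\end{lem}

\begin{proof}
If $j$ is alive, then $E_j=o(1)$, so $\int\Psi_jLu=\int u\psi_j\ge cA_j$. The triangle inequality gives $G(x,y)\ge c\,\Phi_j(x)\Phi_j(y)$. As $Lu\ge0$, the lower bound follows.

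For the upper bound, take $C_1$ such that $U_j[\hat T,z,\mu]\le C_1A_j\Phi_j$ for all admissible parameters. Define $t_{j,l}$ by $T_j-t_{j,l}=2^{-l}(T_j-t_*)$, and consider those $l\ge0$ with $t_{j,l}<\bar t$ and $t_{j,l}\le t_j$. At time $t_{j,l}$ the integral of $\Phi_j^{p+1}$ over $\{u\ge2C_1A_j\Phi_j\}$ is at most $CE_j=o(1)$. Choose a smooth function $0\le f_{j,l}\le1$ which equals $1$ on this set and has $\int f_{j,l}\Phi_j^{p+1}=o(1)$. Then
\be\label{eq-corr}
L^{-1}(f_{j,l}\Phi_j^p)=o(1)\,\Phi_j .
\ee
Indeed, by \eqref{eq-green} the complement of $B(x_j,\ell\la_j)$ contributes at most $C\Phi_j/\ell$. For fixed $\ell$ the ball contributes $o(1)\Phi_j$, by H\"older's inequality.

Let $\chi_l(t)$ be cutoff functions equal to $1$ on $[t_{j,l},t_{j,l+1}]$ and supported in $[t_{j,l-1},t_{j,l+2}]$, with $|\chi_l'|\le C/(T_j-t)$. Put $f_j=\sum_l\chi_lf_{j,l}$ for $t\le t_j$, and keep $f_j$ constant in time afterwards. Our barrier is
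$$\bar u=C_2\sum_jA_j\Psi_j+C_3\sum_jA_jL^{-1}(f_j\Phi_j^p),$$
where $C_2$ is chosen so that $\bar u\ge2^{\alpha+2}C_1v$. For any fixed $C_3$, \eqref{eq-corr} and Lemma \ref{lem-ansatz}(d) give $\bar u\le Cv$ and $|\bar u_t|\le CZ$, with $C$ independent of $C_3$ once $s_0$ is large.

We have $u<\bar u$ at $t_*$. Suppose that $u$ first touches $\bar u$ at $(x,t)$. Let $j$ be alive, with $t\in[t_{j,l},t_{j,l+1}]$. Then
$$u(x,t_{j,l})\ge u(x,t)\ge2C_1(A_j\Phi_j)(x,t_{j,l}),$$
so $f_j(x,t)\ge1$. At the touching point $Lu\ge L\bar u$ and $u_t\ge\bar u_t$, with left derivatives. Thus $\beta L\bar u\le-p\bar u^{p-1}\bar u_t\le Cv^{p-1}Z$. Lemmas \ref{lem-key} and \ref{lem-ansatz}(a) turn this into
$$C_2F+C_3\sum_{j\ \mathrm{alive}}A_j\Phi_j^p\le C_4\sum_{j\ \mathrm{alive}}A_j\Phi_j^p+(C_4\eta+o(1))F,$$
where $C_4$ is independent of $C_3$ and $\eta$. This is impossible if $C_3=C_4$ and $\eta\le C_2/(2C_4)$.
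\end{proof}

From now on $\eta$ is fixed. For alive $i$ put
$$\cN_i=u^p-U_i^p-pU_i^{p-1}(u-U_i)\ge0,\qquad\Omega_i(t)=\{v_i\ge A_i\Phi_i\}.$$
By Lemma \ref{lem-barrier}, $u+U_i\le Cv_i$ on $\Omega_i$, and $u\le CU_i$ outside $\Omega_i$. Let $\nu_D$ be the velocity which corresponds to $D$, namely $\mu_i'/\mu_i$ or a component of $z_i'/\mu_i$.

\begin{lem}[Equations for the parameters]\label{lem-mod}
Let $i$ be alive and $H=\hat T_i-t$. Then
\be\label{eq-speed}
|\hat T_i'|+H|\nu_D|\le C\Gamma\ep_i,
\ee
\be\label{eq-mod}
H\nu_D\;p\int_{\R^n}V^{p-1}(DV)^2=\beta H^{-\beta}\int\cN_i\,DP+o(\ep_i).
\ee
\end{lem}

\begin{proof}
Differentiating \eqref{eq-orth} in time and using \eqref{eq-u} and \eqref{eq-P}, we get
\begin{multline*}
\beta\hat T_i'\int P^pX+\sum_DH\nu_D\;p\int P^{p-1}DP\;X\\
=-\beta H^{-\alpha}\int(u-U_i)LX+O(\la_i)+O\Big(E_i\sum_DH|\nu_D|\Big).
\end{multline*}
Up to $o(1)$, the matrix on the left is diagonal and invertible. Since $U_i^{p-1}|u-U_i|\le|u^p-U_i^p|$, the first term on the right is $O(E_i)$. This proves \eqref{eq-speed}.

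For $X=DP$ we may replace $LX$ by $pP^{p-1}X$ at the cost of $O(\la_i)$. Indeed, by $|u-U_i|^p\le|u^p-U_i^p|$, H\"older's inequality and $\beta<n$,
$$H^{-\alpha}\int|u-U_i|(\la_i+d(\cdot,x_i))\Phi_i^p\le CE_i^{1/p}\Big(\int(\la_i+d(\cdot,x_i))^\beta\Phi_i^{p+1}\Big)^{1/\beta}\le C\la_i .$$
Finally $pP^{p-1}(u-U_i)=H^{-1}(u^p-U_i^p-\cN_i)$, and \eqref{eq-orth} gives \eqref{eq-mod}.
\end{proof}

A bubble may contain many smaller ones, so $u/U_i$ need not be close to $1$ even in its core. For this reason we prove stability in $L^1$.

\begin{lem}[Stability of each bubble]\label{lem-stab}
Consider times at which $i$ is alive.
\begin{itemize}
\item[(a)] Over any time interval on which $T_i-t$ changes by the factor $e$,
$$\int\Big(A_i^{-p}\int_{M\setminus\Omega_i}\cN_i\Phi_i\Big)\frac{dt}{T_i-t}=o(\ep_i).$$
\item[(b)] If $\Gamma$ and then $s_0$ are large, then $E_i\le\frac12\Gamma\ep_i$.
\end{itemize}
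\end{lem}

\begin{proof}
Fix $S\ge1$ and an interval $[t',t'']$ with $T_i-t''=e^{-S}(T_i-t')$. Freeze $\hat T,z,\mu,\theta,\Phi$ at their values for the bubble $i$ at $t'$, and let $U=(\hat T-t)^\alpha P$. With $\delta=\Gamma\ep_i(t')$ put
$$\tau=\log\frac{\hat T-t'}{\hat T-t},\qquad f=\frac{u^p-U^p}{\delta(\hat T-t)^\beta},\qquad\phi=\frac{u-U}{\delta(\hat T-t)^\alpha}.$$
Then $\tau$ runs over $[0,S+o(1)]$, we have $P^{p-1}|\phi|\le|f|$, and
\be\label{eq-f}
f_\tau=\beta(f-L\phi)+\beta(P^p-LP)/\delta .
\ee
By \eqref{eq-P}, the last term is $o(1)$ in $L^1(\Phi)$. As $f$ and $\phi$ have the same sign, Kato's inequality with the weight $\Psi=L^{-1}(\Phi^p/\theta)$ gives
\be\label{eq-kato}
\frac d{d\tau}\int|f|\Psi+\beta\int|\phi|\,\Phi^p/\theta\le\beta\int|f|\Psi+o(1).
\ee
Since $\int|f|\Phi\le C$ at $\tau=0$, we obtain
\be\label{eq-tight}
\sup_\tau\int|f|\Phi+\iint|\phi|\,\Phi^p/\theta\le C_S .
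\ee
By \eqref{eq-mass2}, $\int_{\Omega_i}|f|\Phi\le C/\Gamma$. Outside $\Omega_i$ we have $u\le CU$, and so
\be\label{eq-taylor}
|f|\le C\Phi^{p-1}|\phi|,\qquad|f-pP^{p-1}\phi|\le C\Phi^{p-1}|\phi|\min(1,\delta|\phi|/\Phi).
\ee

Now take a sequence of such configurations with $s_0\to\infty$ and $\delta\to0$. Dilate by $1/\mu$ about $z$. Multiply $\phi,P,\Phi$ by $\mu^a$ and $f$ by $\mu^{a+2}$, so that the integrals above are unchanged. Locally on $\R^n$ we then have $L\to-c_n\Delta$ and $P\to V:=V_{0,1}$.

For $m\ge1$ let $\phi_m$ be the truncation of $\phi$ at heights $\pm m$. Multiply \eqref{eq-f} by $\phi_m$ times the square of a spatial cutoff function. At each point $f$ is an increasing function of $\phi$ which does not depend on $\tau$. Hence $f_\tau\phi_m$ is the $\tau$-derivative of a quantity between $0$ and $m|f|$. The term containing the gradient of the cutoff is $O(m)$, after one more integration by parts. So on each fixed ball $B$,
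$$\iint_B\big(|\nabla\phi_m|^2+\phi_m^2\big)\le C_{B,S}\,m .$$
The inequality $\int_B|\phi_m|^{2+2/n}\le C_B\|\phi_m\|_{H^1}^2\|\phi_m\|_{L^1}^{2/n}$ now shows that the part of $\{|\phi|>m\}$ over $B$ has measure at most $C_{B,S}\,m^{-1-2/n}$. Thus $\phi$ is locally uniformly integrable. The factor $1/\theta$ in \eqref{eq-tight} controls the region far from the origin. Therefore \eqref{eq-taylor} gives
\be\label{eq-lin}
\iint_{M\setminus\Omega_i}|f-pP^{p-1}\phi|\,\Phi\to0 .
\ee
By \eqref{eq-speed}, replacing $U$ by $U_i$ changes $\phi$ by at most $C_S\Phi$. So the same argument applies with $U_i$, and this proves (a).

For (b), let also $\Gamma\to\infty$ along the sequence, with $s_0$ growing so fast that $\delta$ and all terms $o(1)$ still tend to zero. Then \eqref{eq-lin} holds with $M$ in place of $M\setminus\Omega_i$. The gradient bound and the uniform integrability show that $\phi$, and hence $f$, is equicontinuous in $L^1_{loc}$ under spatial translations. By \eqref{eq-f}, spatial mollifications of $f$ are equicontinuous in $\tau$. With the control far from the origin, it follows that a subsequence of $f$ converges in the space-time norm $L^1(\Phi)$. Write the limit as $pV^ph$, and view $h$ as a function on the round sphere $(\R^n\cup\{\infty\},V^{\frac4{n-2}}dy^2)$.

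Let $Y$ be a spherical harmonic of degree $l$. Then
$$-c_n\Delta(VY)=\varkappa_lV^pY,\qquad\varkappa_l=1+\frac{4l(l+n-1)}{n(n-2)} .$$
The test functions $X=L^{-1}(\chi V^pY)$ are bounded by $C\|Y\|_\infty\Phi$ and converge locally to $VY/\varkappa_l$. By \eqref{eq-f}, $\int fX$ converges along a subsequence to a function $c_Y(\tau)=(p/\varkappa_l)\int_{S^n}hY$ with
$$c_Y'=\beta(1-\varkappa_l/p)\,c_Y,\qquad|c_Y(0)|\le C\|Y\|_\infty .$$
By \eqref{eq-orth}, $c_Y(0)=0$ for $l\le1$. For $l\ge2$ we have $\varkappa_l>\varkappa_1=p$. Summing over an orthonormal basis gives $\|h(\tau)\|_{L^1}\le Ce^{-c\tau}$ for $\tau\ge1$, with $c,C$ independent of $S$. Applying \eqref{eq-kato} on the last unit of time, we get $\int|f|\Phi\le Ce^{-cS}+o(1)$ at $t''$. Hence $E_i(t'')\le(Ce^{-cS}+o(1))\delta$.

Fix $S\ge2$ with $Ce^{-cS}\le\frac14$. Since the sequence was arbitrary, $E_i(t'')\le\frac12\Gamma\ep_i(t'')$ once $\Gamma$ and then $s_0$ are large. It remains to treat the times with $T_i-t\ge e^{-S}(T_i-t_*)$. There \eqref{eq-initial} and \eqref{eq-kato} give $E_i\le C_S\ep_i$, which is at most $\frac12\Gamma\ep_i$ for large $\Gamma$.
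\end{proof}

\begin{lem}[The law of motion]\label{lem-motion}
Let $s'<s''$ lie in the closure of one stage, with $i\in Q$ alive at these times. Then
\be\label{eq-motion}
\log\frac{\mu_i(s')}{\mu_i(s'')}=\gamma\int_{s'}^{s''}\sum_{\substack{j\in Q\setminus i\\ j\ \mathrm{alive}}}\Big(\frac{\mu_i\mu_j}{d_{ij}^2}\Big)^ads+o(1).
\ee
Moreover, $|z_i|=o(\la_i)$ whenever $i$ is alive.
\end{lem}

\begin{proof}
We integrate \eqref{eq-mod} against $dt/H$. By \eqref{eq-speed} we may discard a bounded number of unit intervals in $\log(T_i-t)$. We may also discard the times at which several bubbles of $Q$ are present and $s$ is within $\sqrt s$ of a power of $2$. If only $i$ is present in $Q$, the right side of \eqref{eq-mod} is $o(\ep_i)$ in the mean, by Lemma \ref{lem-stab}(a) and \eqref{eq-mass1}.

At the remaining times all present $j\in Q$ are alive, and $\hat T_j-t=(1+o(1))|t|$. Fix a large $\ell$ and let $B_j=B(x_j,\ell\la_Q)$ for $j\in Q\setminus i$. We first estimate $|t|^{-\beta}\int\cN_i\Phi_i$ outside these balls. The part in $M\setminus\Omega_i$ is $o(\ep_i)$ in the mean. By \eqref{eq-mass1}, the part in $\Omega_i$ is at most
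$$o(\ep_i)+C\sum_{j\in Q\setminus i}\int_{M\setminus B_j}\Phi_j^p\theta_j^{-1}\Phi_i\le(o(1)+C/\ell)\,\ep_i .$$
On $B_j$ we have $U_i=o(U_j)$. Since also $E_j=o(1)$,
$$\int_{B_j}\cN_i=|t|^\beta\mu_j^a\Big(\int V_{0,1}^p+O(\ell^{-2})+o(1)\Big).$$
On the same ball, the function $P$ of the bubble $i$ satisfies
$$\mu\partial_\mu P=(ac_*+o(1))\,\mu_i^ad_{ij}^{-2a},\qquad\mu\partial_zP=o(1)\,\mu_i^ad_{ij}^{-2a}.$$
As $\ell$ is arbitrary, the definition of $\gamma$ gives \eqref{eq-motion}. We also see that $z_i$ moves by $o(\la_i)$ in each stage. Except in at most two stages, $\la_i$ decreases by a factor of at least $2$ per stage as $s$ increases. Summing from $t_*$ and using \eqref{eq-initial}, we get $|z_i|=o(\la_i)$.
\end{proof}

\begin{prop}[Choice of the initial data]\label{prop-shoot}
If $K$ is large, there is $\zeta$ for which the solution of \eqref{eq-u}, \eqref{eq-ivp} is controlled before $t_0$.
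\end{prop}

\begin{proof}
Let $\cC_i^{m,\pm}$ be the set of $\zeta$ for which there is $t\in[t_*,\min(t_i,t_0)]$ such that $u$ is controlled before $t$ and $\pm\xi_i^m(t)\ge b_i^m(t)$. These sets are closed. This follows from Lemma \ref{lem-barrier}, continuous dependence on the data, and the lower semicontinuity of $b_i^m$. Taking $t=t_*$ and using \eqref{eq-initial}, we see that $\cC_i^{m,\pm}$ contains the face $\zeta_i^m=\pm2$.

We claim that $\cC_i^{m,+}\cap\cC_i^{m,-}=\emptyset$. If not, there are $t'<t''$ such that $u$ is controlled before $t''$, and $\xi_i^m$ reaches its threshold at both times, with opposite signs.

For $m=1$ this is impossible. At $t'$ we have $|\hat T_i-T_i|=s_0^{-1/2}(T_i-t)$, while $|\hat T_i'|\le C\Gamma/s_0$ by \eqref{eq-speed}. So $|\xi_i^1|$ would exceed $1$ right after $t'$.

For $m=2$ we drop the superscript and move in the direction of increasing $s$. For $s\le2^{k_Q}$, \eqref{eq-motion} shows that $\xi_i$ is constant up to $o(1)$. The same holds on each short interval $[2^k,2^k+\log(1+\eta)]$. On the rest of a stage $k\ge k_Q$, the bubble $i$ has an alive {\em partner} $j$, whose index set differs from that of $i$ only at $k$. Use $\vartheta=-a\log\la_Q$ as the time variable. In this variable the stage has length $(aK+\frac12)\log2+o(1)$. By \eqref{eq-la} and \eqref{eq-motion}, both $\xi_i$ and $\xi_j$ satisfy
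$$\frac{d\xi}{d\vartheta}=1-e^{\xi_i+\xi_j}+\mbox{error}.$$
The integral of the error over any subinterval is at most $C_nK2^{-2aK}+o(1)$ in absolute value. Here the first term accounts for the other bubbles of $Q$, and $C_n$ depends only on $n$.

Without errors, $\xi_i-\xi_j$ is constant, and the sum $\Sigma=\xi_i+\xi_j$ solves $\Sigma'=2(1-e^\Sigma)$. So $\Sigma$ tends to $0$ monotonically and exponentially. The right side of this equation is decreasing in $\Sigma$, so an error term changes the solution by at most twice the supremum of its primitive. For large $K$ we conclude the following, up to an error of $\frac1{100}$. Within the stage, $\xi_i$ stays between its starting value and the starting value of $(\xi_i-\xi_j)/2$. If the whole stage is traversed, it ends at the latter value.

By symmetry assume that $\xi_i(t'')<0$. Since $|\xi_j|\le1$, we have $\xi_i\le0.6$ on the rest of the stage of $t''$. In each following stage the partner is newborn and $t_j<t''$, so it starts with $|\xi_j|\le\frac1{10}$. If $\xi_i\le0.6$ at the start of such a stage, then $\xi_i\le0.7$ throughout and $\xi_i\le0.6$ at its end. Hence $\xi_i(t')\le0.7<b_i^2(t')$. This proves the claim.

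We apply the Poincar\'e--Miranda theorem to the functions
$$\operatorname{dist}(\zeta,\cC_i^{m,-})-\operatorname{dist}(\zeta,\cC_i^{m,+}),$$
which have opposite signs on the faces $\zeta_i^m=\pm2$. They have a common zero $\zeta$. By the claim, it lies in none of the sets $\cC_i^{m,\pm}$. Let $\bar t\le t_0$ be maximal such that the corresponding solution is controlled before $\bar t$. At $\bar t$ we have $|\xi_i^m|<b_i^m$ for all alive $i$, by the choice of $\zeta$. The bounds for $E_i$ and $z_i$ are strict as well, by \eqref{eq-initial} and Lemmas \ref{lem-stab} and \ref{lem-motion}. Therefore $\bar t=t_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
For each large $k_*$, Proposition \ref{prop-shoot} gives a solution on $[t_*,t_0]$. By Lemmas \ref{lem-barrier} and \ref{lem-ansatz}(c) it satisfies \eqref{eq-twosided}, with $C$ and $t_0$ independent of $k_*$. On compact time intervals these solutions are thus uniformly bounded above and away from zero. By parabolic regularity a subsequence converges smoothly as $k_*\to\infty$. The limit is the required solution.
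\end{proof}

\section{The geometry of ancient solutions}\label{sec-geom}

We first estimate the curvature of the solutions just constructed.

\begin{thm}\label{thm2}
The solution of Theorem \ref{thm1} is of order $\om$.
\end{thm}

\begin{proof}
We use the interior H\"older estimate for singular equations of porous medium type \cite[Appendix B]{DGV}. It says that a solution $0\le w\le1$ of $w_t=\operatorname{div}(\mathbf A(x)\nabla w^{1/p})$ in a unit backward cylinder is H\"older continuous in the half cylinder. The exponent and the norm depend only on $n$, $p$ and the ellipticity constants of $\mathbf A$.

Fix $(x,t)$ with $t\ll0$, and let $r_0=r(x,s)$ and $\om=\om(s)$. By (P1) and (P2), $r\asymp r_0$ on $B(x,r_0/2)\times[(1+\om^{-N-1})t,\,t]$. Divide lengths by $r_0$ and times by $|t|$. Then $\tilde u=|t|^{-\alpha}r_0^au$ solves \eqref{eq-u} for a background metric with uniform bounds in every $C^k$. It satisfies $\om^{-C}\le\tilde u\le\om^C$ on a ball of fixed size, for a time $\om^{-N-1}$.

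On a smaller fixed ball, a uniformly smooth conformal change makes the background scalar flat. In coordinates with constant volume density, $w=\tilde u^p$ then solves an equation of the above form. Apply the H\"older estimate after scaling $w$, $x$ and $t$ by powers of $\om$. It shows that $\frac12\le\tilde u/\tilde u(x,t)\le2$ on a backward cylinder of size $\om^{-C'}$. After one more such scaling the equation is uniformly parabolic. The De Giorgi--Nash and Schauder estimates give $|\nabla\tilde u|+|\nabla^2\tilde u|\le\om^{C''}$ at $(x,t)$. Hence $|t|\,|\Rm|$ is bounded by a power of $\om$.
\end{proof}

We now turn to an arbitrary ancient solution $g$ on $(-\infty,t_0]$, where $t_0=-e^{s_0}$ and $s_0\ge1$. We write it as in \eqref{eq-rho}. Constants may now depend on $g$.

\begin{thm}\label{thm3}
If $g$ is of order $\om$, then $\rho$ is $\om$-equivalent to an $\om$-profile.
\end{thm}

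The proof rests on three lemmas, one for each condition in Definition \ref{defn-profile}.

\begin{lem}[The integral bound]\label{lem-morrey}
For all $x\in M$, $0<\si\le1$ and $s\ge s_0$,
$$\int_{B(x,\si)}\rho^{-a-2}\le C\si^a .$$
In particular, $\sup_{B(x,\si)}\rho\ge c\,\si$.
\end{lem}

\begin{proof}
Let $\theta,\Phi$ have center $x$ and scale $\si$, and put $I(t)=\int u^pL^{-1}(\Phi^p/\theta)$. Since $\beta<n$, we have $\int\Phi^{p+1}\theta^{-\beta}\le C$. So \eqref{eq-green} and H\"older's inequality give
$$-I'=\beta\int u\,\Phi^p/\theta\le CI^{1/p}.$$
As $I(t_0)\le C$, it follows that $I(t)\le C|t|^\beta$. Finally, $u^p=|t|^\beta\rho^{-a-2}$ and $\Phi\ge c\si^{-a}$ on $B(x,\si)$.
\end{proof}

\begin{lem}[The Lipschitz bound]\label{lem-lip}
Let $k(t)=1+(|t|\max_M|\Rm|)^{1/2}$. Then $\rho+|\nabla\rho|\le Ck(t)$ for all $t\le t_0$.
\end{lem}

\begin{proof}
Let $\mathsf S_0$ be the Schouten tensor of $g_0$. The formula for the Schouten tensor of $\rho^{-2}g_0$ gives
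\be\label{eq-schouten}
\big|\rho\nabla^2\rho-\tfrac12|\nabla\rho|^2g_0+\rho^2\mathsf S_0\big|\le Ck^2 .
\ee
At a maximum of $|\nabla\rho|$ we have $\nabla^2\rho(\nabla\rho,\nabla\rho)=0$. Hence $|\nabla\rho|\le C(k+\max\rho)$, and it remains to bound $\max\rho/k$.

Suppose that this ratio tends to infinity along times $t_m$. A subsequence of $\rho_m=\rho/\max\rho$ converges uniformly to a Lipschitz function $\rho_\infty$ with maximum $1$. By \eqref{eq-schouten}, the convergence is locally $C^2$ on $\Omega=\{\rho_\infty>0\}$, and $\rho_\infty$ is smooth there. The metric $\rho_\infty^{-2}g_0$ on $\Omega$ is flat. It is complete, because $\rho_\infty$ is Lipschitz. Since $L\rho_m^{-a}\ge0$ and $G\ge c$, we have
$$1=\min\rho_m^{-a}\ge c\int L\rho_m^{-a}\ge c\int\rho_m^{-a}.$$
So $\Omega$ has full measure, and $g_0$ is locally conformally flat.

The Yamabe constant is positive, so the Euclidean Sobolev inequality holds on each component of $\Omega$. A component is therefore complete and flat with Euclidean volume growth, and so it is isometric to $\R^n$. We obtain a conformal embedding $\pi:\R^n\to M$. Lift it to a map $\tilde\pi$ into the universal cover of $M$. By Liouville's theorem, the developing map $\mathrm{dev}$ can be normalized so that $\mathrm{dev}\circ\tilde\pi$ is the inclusion of $\R^n$ in $S^n$. As $M$ is compact, $\tilde\pi(\R^n)$ has a boundary point, which $\mathrm{dev}$ must send to $\infty$. By uniqueness of lifts, the local inverse of $\mathrm{dev}$ at that point extends $\tilde\pi$ across $\infty$. Thus $\pi$ extends to a conformal covering $S^n\to M$. It is injective off one point, so it is a diffeomorphism.

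We finish by reflection, as in \cite{Y}. Write $\pi^*g=\hat u^{\frac4{n-2}}dy^2$. Suitable constant multiples $\hat u_m$ of $\hat u(\cdot,t_m)$ are superharmonic and tend to $1$ in $C^1_{loc}$. Fix $\ell>0$. For large $m$ we have
\be\label{eq-kelvin}
\hat u(y,t)\ge(\ell/|y|)^{n-2}\,\hat u(\ell^2y/|y|^2,t),\qquad|y|\ge\ell,
\ee
at $t=t_m$. For $|y|\le2\ell$ this follows from the $C^1$ convergence. For $|y|\ge2\ell$ it follows from the minimum principle, which gives $\hat u_m\ge(1-o(1))(2\ell/|y|)^{n-2}$. Both sides of \eqref{eq-kelvin} define smooth Yamabe flows on the closed cap $\{|y|\ge\ell\}\cup\{\infty\}$, and they agree on its boundary. By comparison, \eqref{eq-kelvin} holds at $t_0$. Hence
$$\lim_{|y|\to\infty}|y|^{n-2}\hat u(y,t_0)\ge\ell^{n-2}\hat u(0,t_0)$$
for every $\ell$, which is absurd.
\end{proof}

The last lemma says that the rescaled solution cannot concentrate much further as time increases. Reflection is not available on a general manifold. We compare instead with the modulus of continuity of the logarithm of a bubble. It turns out to be an exact stationary solution of the two point equation.

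\begin{lem}[Almost monotonicity]\label{lem-mono}
Let $s_1\ge s_0$. Let $\kappa\ge s_1$ be a sufficiently large number which bounds $\rho$, $|\nabla\rho|$ and $|t|\,|\Rm|$ for $s_0\le s\le s_1$. Then
$$\rho(x,s)\ge\kappa^{-8}\rho(x,s_1)\qquad\mbox{for }x\in M,\ s_0\le s\le s_1 .$$
\end{lem}

\begin{proof}
Let $\rho_1=\rho(\cdot,s_1)$. In this proof distances and derivatives refer to $\hat g=\rho_1^{-2}g_0$, whose curvature is bounded by $\kappa$. Put $\tau=s_1-s\in[0,\kappa]$, $f=\rho/\rho_1$ and $w=\log f$. Then $w=0$ at $\tau=0$, we have $|\nabla f|\le\kappa(1+f)$, and
\be\label{eq-wflow}
w_\tau=(n-1)f^2\big(\Delta w-a|\nabla w|^2\big)+\tfrac12f^2R_{\hat g}-\tfrac12 .
\ee
Set $\epsilon=\kappa^{-7}$ and $\la=\epsilon e^{-\tau/\kappa}$. For $z=d/\la\in[0,\kappa^2]$ define
$$S=z-\epsilon z^2,\qquad W=\sqrt{1+S^2},\qquad\varphi(d,\tau)=2\operatorname{arcsinh}S .$$
We claim that
\be\label{eq-modulus}
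w(y,\tau)-w(x,\tau)<\varphi(d(x,y),\tau)\qquad\mbox{whenever }0<d(x,y)\le\kappa^2\la .
\ee

The weak form of \eqref{eq-modulus} implies $f\ge c\la$. Indeed, let $B$ be the $g_0$-ball of radius $\la\rho_1(x)/2$ about $x$. On $B$ the ratio $\rho_1/\rho_1(x)$ lies in $[\frac12,2]$. So $B$ is within distance $\la$ of $x$, and $f\le6f(x)$ on $B$. Thus $\rho\le12\rho(x)$ on $B$, and Lemma \ref{lem-morrey} applies. In particular, the claim implies the lemma.

The weak form also implies $|\nabla w|<\varphi_d(0,\tau)$. Indeed $\varphi_{dd}(0,\tau)<0$, while a centered difference of $w$ along a geodesic has no quadratic term. Consequently, if the claim fails, then at a first time $\tau>0$ equality holds for a pair $x,y$ with $0<d\le\kappa^2\la$.

Write $f_x=f(x)$ and $f_y=f(y)$. Then $f_y/f_x=(S+W)^2$, and the gradient bound for $f$ gives
$$(z+z^2/2)f_x\le f_y-f_x\le2\kappa\la z(1+f_x).$$
Hence $(1+z)f_x\le4\kappa\la$. Together with $f_x\ge c\la$, this yields
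\be\label{eq-sizes}
z\le C\kappa,\qquad f_y\le C\kappa^2\la,\qquad c\le f_xf_y/\la^2\le C\kappa^3 .
\ee
In particular $z<\kappa^2$, so we may vary $x$ and $y$ freely.

Take a parallel orthonormal frame along a minimizing geodesic from $x$ to $y$, with $e_n$ tangent to it. The first variation gives $\nabla w=\varphi_de_n$ at both points. For $i<n$ move $x$ and $y$ along geodesics with velocities $f_xe_i$ and $f_ye_i$, interpolating linearly in between. For $i=n$ use the velocities $-f_xe_n$ and $f_ye_n$. Since $d\varphi_d\le4$, the second variation of length gives
$$f_y^2\Delta w(y)-f_x^2\Delta w(x)\le\varphi_{dd}(f_x+f_y)^2+(n-1)\frac{\varphi_d}d(f_y-f_x)^2+C\kappa f_y^2 .$$
We have $f_x+f_y=2W\sqrt{f_xf_y}$ and $f_y-f_x=2S\sqrt{f_xf_y}$. So by \eqref{eq-wflow},
$$\varphi_\tau\le w_\tau(y)-w_\tau(x)\le4(n-1)f_xf_y\,\mathcal E+C\kappa f_y^2,$$
where
$$\mathcal E=\varphi_{dd}W^2+(n-1)\frac{\varphi_d}dS^2-a\varphi_d^2SW .$$
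Inserting $\la\varphi_d=2S'/W$ and $\la^2\varphi_{dd}=2S''/W-2SS'^2/W^3$, we obtain
$$\la^2\mathcal E=2S''W+2(n-1)\frac{SS'}W\Big(\frac Sz-S'\Big)\le-4\epsilon+2(n-1)\,\epsilon\kappa^2\frac SW .$$
On the other hand $\varphi_\tau=2zS'/(\kappa W)\ge S/(\kappa W)$. With \eqref{eq-sizes} we arrive at
$$\frac1\kappa\,\frac SW\le C\kappa^5\epsilon\,\frac SW-c\,\epsilon+C\kappa^5\epsilon^2 .$$
Since $\epsilon=\kappa^{-7}$, this is false for large $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Take $s_0$ large. By Lemma \ref{lem-lip} there is $N_0$ such that $\kappa=\om(s_1)^{N_0}$ is admissible in Lemma \ref{lem-mono} for every $s_1\ge s_0$. Define
$$r(x,s)=\min_{s_0\le s'\le s}\om(s')^{-N_0}\rho(x,s').$$
Then $r\le1$, $r$ satisfies (P1), and $r$ is nonincreasing in $s$. Lemma \ref{lem-mono} gives $\om^{-9N_0}\rho\le r\le\rho$. So (P3) follows from Lemma \ref{lem-morrey}. Finally, $\partial_s\log\rho=\frac12(1-|t|R)$ and $\om'\le\om^2$, which gives (P2).
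\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}]
Part (i) is Theorem \ref{thm3}. Part (ii) combines Theorems \ref{thm1} and \ref{thm2}. Two solutions are clearly $\om$-equivalent exactly when their profiles are.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Take $\om=s$ and $r=\min\big(1,\inf_{y\in\Lambda}(d(\cdot,y)+e^{-b(y)s})\big)$. Conditions (P1) and (P2) are immediate. For $\si'\le\si$, the set $\{r<\si'\}\cap B(x,\si)$ has volume at most $C\si^a(\si')^{n-a}$, and $n-a=a+2$. So each dyadic range of values of $r$ below $\si$ contributes at most $C\si^a$ to the integral in (P3). The same is true of the set $\{r\ge\si\}$. There are at most $Cs$ such ranges. Hence (P3) holds, and Theorem \ref{thm}(ii) applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Recall that $g(t)$ is nonincreasing. So for each point $x$ of the given set there is a rational $b>0$ with $\rho(x,m)\le e^{-bm}$ for infinitely many integers $m$. By Lemma \ref{lem-lip}, $\rho(\cdot,m)$ has Lipschitz constant $e^{o(m)}$. Lemma \ref{lem-morrey} then shows that an $e^{-bm}$-separated subset of $\{\rho(\cdot,m)\le e^{-bm}\}$ has at most $e^{abm+o(m)}$ points. The upper limit of these sets therefore has dimension at most $a$.

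For the last assertion, apply Corollary \ref{cor1} with $b\equiv1$ to a point, or to an Ahlfors regular Cantor set of any dimension in $(0,a]$.
\end{proof}

\begin{remark}\label{rem-log}
The bound $|\Rm|\le(\log|t|)^C/|t|$ in Corollary \ref{cor1} cannot in general be improved to a type I bound. Let $\Lambda$ be Ahlfors regular of dimension exactly $(n-2)/2$, and let $b\equiv1$. Suppose that the corresponding class contained a type I solution. Its function $\rho$ would tend to zero on $\Lambda$, and it would be uniformly Lipschitz by Lemma \ref{lem-lip}. Lemma \ref{lem-morrey} and Fatou's lemma would then make $d(\cdot,\Lambda)^{-(n+2)/2}$ integrable, which it is not. An explicit type II solution on $S^4$ which concentrates on a circle, and so has this borderline dimension, is given in \cite{CKM1}.
\end{remark}

\begin{thebibliography}{DDKS2}

\bibitem[AC]{AC} B. Andrews and J. Clutterbuck, {\em Sharp modulus of continuity for parabolic equations on manifolds and lower bounds for the first eigenvalue}, Anal. PDE 6 (2013), 1013--1024.

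\bibitem[BG]{BG} L. Boccardo and T. Gallou\"et, {\em Non-linear elliptic and parabolic equations involving measure data}, J. Funct. Anal. 87 (1989), 149--169.

\bibitem[B1]{B1} S. Brendle, {\em Convergence of the Yamabe flow for arbitrary initial energy}, J. Differential Geom. 69 (2005), 217--278.

\bibitem[B2]{B2} S. Brendle, {\em Convergence of the Yamabe flow in dimension 6 and higher}, Invent. Math. 170 (2007), 541--576.

\bibitem[CKM1]{CKM1} H. Chen, S. Kim and M. Musso, {\em Symmetry breaking and moduli for ancient Yamabe flows on the sphere}, arXiv:2606.22355.

\bibitem[CKM2]{CKM2} H. Chen, S. Kim and M. Musso, {\em Soliton resolution and classification for ancient Yamabe flows on the sphere}, arXiv:2612.23179.

\bibitem[Ch]{Ch} B. Chow, {\em The Yamabe flow on locally conformally flat manifolds with positive Ricci curvature}, Comm. Pure Appl. Math. 45 (1992), 1003--1014.

\bibitem[DDKS1]{DDKS1} P. Daskalopoulos, M. del Pino, J. King and N. Sesum, {\em Type I ancient compact solutions of the Yamabe flow}, arXiv:1509.08803.

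\bibitem[DDKS2]{DDKS2} P. Daskalopoulos, M. del Pino, J. King and N. Sesum, {\em New type I ancient compact solutions of the Yamabe flow}, arXiv:1601.05349.

\bibitem[DDS]{DDS} P. Daskalopoulos, M. del Pino and N. Sesum, {\em Type II ancient compact solutions to the Yamabe flow}, J. Reine Angew. Math. 738 (2018), 1--71.

\bibitem[DHS]{DHS} P. Daskalopoulos, R. Hamilton and N. Sesum, {\em Classification of ancient compact solutions to the Ricci flow on surfaces}, J. Differential Geom. 91 (2012), 171--214.

\bibitem[DGV]{DGV} E. DiBenedetto, U. Gianazza and V. Vespri, {\em Harnack's inequality for degenerate and singular parabolic equations}, Springer, 2012.

\bibitem[GWZ]{GWZ} H. Guo, K. Wang and M. Zhou, {\em The Hamel--Nadirashvili conjecture for the Fisher--KPP equation}, arXiv:2610.27896.

\bibitem[HN]{HN} F. Hamel and N. Nadirashvili, {\em Travelling fronts and entire solutions of the Fisher--KPP equation in $\R^N$}, Arch. Ration. Mech. Anal. 157 (2001), 91--163.

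\bibitem[HP]{HP} M. A. Herrero and M. Pierre, {\em The Cauchy problem for $u_t=\Delta u^m$ when $0<m<1$}, Trans. Amer. Math. Soc. 291 (1985), 145--158.

\bibitem[K]{K} J. R. King, {\em Exact polynomial solutions to some nonlinear diffusion equations}, Physica D 64 (1993), 35--65.

\bibitem[KNV]{KNV} A. Kiselev, F. Nazarov and A. Volberg, {\em Global well-posedness for the critical 2D dissipative quasi-geostrophic equation}, Invent. Math. 167 (2007), 445--453.

\bibitem[SY]{SY} R. Schoen and S.-T. Yau, {\em Conformally flat manifolds, Kleinian groups and scalar curvature}, Invent. Math. 92 (1988), 47--71.

\bibitem[SS]{SS} H. Schwetlick and M. Struwe, {\em Convergence of the Yamabe flow for ``large'' energies}, J. Reine Angew. Math. 562 (2003), 59--100.

\bibitem[Y]{Y} R. Ye, {\em Global existence and convergence of Yamabe flow}, J. Differential Geom. 39 (1994), 35--50.

\end{thebibliography}

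\end{document}
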